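\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BG}{\mathbb G}
\newcommand{\BL}{\mathbb L}
\newcommand{\BP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\oS}{\overline S}
\newcommand{\M}{\mathrm M}
\newcommand{\cM}{\check{\mathrm M}}
\newcommand{\hM}{\hat{\mathrm M}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
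\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{setting}[equation]{Setting}
\newtheorem{example}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title{Topological mirror symmetry for irregular Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Irregular Higgs bundles, mirror symmetry, moduli of sheaves, $p$-adic integration}

\begin{abstract}
We prove the topological mirror symmetry of Hausel--Thaddeus between $\SL_n$ and $\PGL_n$ for Higgs bundles with irregular singularities. The poles may have any order, and the polar parts of the eigenvalues may be ramified and repeated. We assume that the stability condition is generic and that some spectral curve is integral.

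The main theorem is an isomorphism of complexes on the whole Hitchin base, one for each $n$-torsion line bundle on the curve. It gives the equality of perverse Betti numbers, and we also obtain the equality of mixed Hodge numbers in each cohomological degree. The proof combines $p$-adic integration with Lichtenbaum's duality for curves.
\end{abstract}
\maketitle

\section{Introduction}

The Hitchin systems of two Langlands dual groups are fibred over a common base, and their general fibres are torsors under dual abelian varieties. Hausel and Thaddeus \cite{HT01,HT03} read this as an instance of Strominger--Yau--Zaslow mirror symmetry. They conjectured that the Hodge numbers of the moduli space of $\SL_n$-Higgs bundles equal the stringy Hodge numbers of the $\PGL_n$-moduli space, twisted by a gerbe. Their conjecture is now a theorem for Higgs fields without poles \cite{GWZ,LW,MS}, and for parabolic Higgs fields, whose poles are simple \cite{SWW,Shen}.

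Higgs fields with poles of higher order and prescribed polar parts also form holomorphic symplectic integrable systems. By wild non-abelian Hodge theory \cite{BB} they are the counterparts of connections with irregular singularities. Witten's approach to wild ramification in the geometric Langlands programme \cite{Witten} rests on the expectation that mirror symmetry persists for these spaces. In this paper we prove the topological form of that expectation for $\SL_n$ and $\PGL_n$.

\subsection{Mirror symmetry and fixed loci}
Let $X$ be a smooth projective complex curve of genus $g$, with Jacobian $J$, and let $\Gamma=J[n]$. The group $\Gamma$ acts by tensor product on the moduli space $\cM_d$ of stable Higgs bundles of rank $n$ with a fixed determinant of degree $d$. The $\PGL_n$-moduli space in degree $e$ is the orbifold $\hM_e=[\cM_e/\Gamma]$.

Both sides of the conjecture split into $|\Gamma|$ pieces. The cohomology of $\cM_d$ splits according to the characters $\kappa$ of $\Gamma$. The stringy cohomology of $\hM_e$ is a sum over $\gamma\in\Gamma$ of the cohomology of the sectors $Z_\gamma=[\cM_e^\gamma/\Gamma]$, with coefficients in a power of a rank one local system $T_\gamma$. The Weil pairing gives a bijection $\gamma\mapsto\kappa_\gamma$ between the two index sets, and the refined conjecture says that corresponding pieces agree.

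\subsection{The irregular case}
Following Kontsevich--Soibelman \cite[\S8.3]{KS}, we encode the polar parts of a Higgs field in a symplectic surface $S\to X$. It is obtained by blowing up a compactification of $T^*X$ at infinity and removing an anticanonical divisor. Irregular Higgs bundles are then $1$-dimensional sheaves with proper support in $S$, and the Hitchin map $h$ sends a sheaf to its support, which varies in an open subset $B$ of a linear system. Every meromorphic Higgs field with irreducible characteristic polynomial determines such a surface (Example~\ref{ex:higgs}).

The spaces $\cM_d$ and $Z_\gamma$ and the local systems $T_\gamma$ are defined in this generality in Section~\ref{sec:moduli}. They depend on a polarisation $H$, which plays the role of the parabolic weights. Write $Z_\gamma^c$ for the part of $Z_\gamma$ of codimension $c$ in $\hM_e$. It is empty for odd $c$.

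\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
In Setting~\ref{setting}, let $(d,H)$ and $(e,H')$ be generic, and let $\gamma\in\Gamma$.
\begin{enumerate}
\item There is an isomorphism of constructible complexes on $B$
\[
\bigl(Rh_*\BC_{\cM_d}\bigr)_{\kappa_\gamma}\;\cong\;\bigoplus_c Rh_*\bigl(T_\gamma^{d}|_{Z_\gamma^c}\bigr)[-c].
\]
\item For every locally closed subvariety $B'\subset B$ and every $i$, the groups
\[
H^i_c(\cM_d|_{B'},\BC)_{\kappa_\gamma}\qquad\text{and}\qquad\bigoplus_c H^{i-c}_c\bigl(Z^c_\gamma|_{B'},T_\gamma^d\bigr)(-c/2)
\]
have the same mixed Hodge numbers.
\end{enumerate}
\end{theorem}

Take for $B'$ the locus of trace-free spectral curves and sum over $\gamma$. The result is the Hausel--Thaddeus identity for irregular Higgs bundles,
\begin{equation}\label{eq:tms}
h_c^{p,q;i}\bigl(\M^d_{\SL_n}\bigr)=h^{p,q;i}_{c,\mathrm{st}}\bigl(\M^e_{\PGL_n},\alpha^d\bigr)\qquad\text{for all }p,q,i,
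\end{equation}
where $\alpha$ is the natural gerbe. In particular the $E$-polynomial of one side is the twisted stringy $E$-polynomial of the other.

\subsection{Earlier results, consequences and limitations}
Hausel--Thaddeus proved their conjecture in ranks $2$ and $3$, and Gothen--Oliveira \cite{GO} treated full flag parabolic bundles in these ranks. The first proof in all ranks is due to Groechenig--Wyss--Ziegler \cite{GWZ}. Maulik--Shen \cite{MS} gave a sheaf-theoretic proof, which yields an isomorphism over the Hitchin base. The parabolic case in all ranks is due to Su--Wang--Wen \cite{SWW} and Shen \cite{Shen}, and Maneval \cite{Maneval} compares $p$-adic volumes in non-coprime degrees.

Some of these papers allow Higgs fields with values in $K_X(P)$ for a divisor $P$, with the polar part left free. When the leading coefficient at each pole is a regular matrix, fixing the polar part amounts to restricting such a system to a subspace of its base. In coprime degree that case is therefore within reach of \cite{GWZ,MS}. When polar parts of eigenvalues are repeated, the irregular moduli space is no longer such a restriction. To our knowledge \eqref{eq:tms} was not known in this situation, even for $E$-polynomials.

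We use the method of \cite{GWZ}: point counts are written as $p$-adic volumes, and these are compared over the smooth spectral curves. The proofs in \cite{GWZ} use the locus of everywhere regular Higgs fields, both to compare volume forms and to produce rational points on Hitchin fibres. As in \cite{Shen}, that locus is not available here. We compare volume forms through the symplectic form of $S$. For the fibres we use Lichtenbaum's duality between the Picard group and the Brauer group of a $p$-adic curve. It says that a line bundle on $X$ is a norm from the spectral curve $C$ exactly when it is orthogonal to the Brauer classes of $X$ split by $C$. These classes are the ones carried by the $\PGL_n$-Higgs bundles with spectral curve $C$.

Theorem~\ref{thm:intro} shows that the cohomology of $\cM_d$ does not depend on the weights, and that its $\Gamma$-invariant part does not depend on the degree. It also shows that ramification at a single pole forces many isotypic components to vanish (Corollaries~\ref{cor:indep} and~\ref{cor:ram}).

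The isomorphism in the theorem comes from a comparison of traces and is not canonical. We do not treat strictly semistable sheaves, linear systems without an integral member, or other structure groups.

\section{Moduli spaces of sheaves and irregular Higgs bundles}\label{sec:moduli}

In this section the ground field is $\BC$. We fix a point $x_0\in X$.

\subsection{Spectral surfaces}

\begin{setting}\label{setting}
Let $\pi\colon\oS\to X$ be a smooth projective surface with general fibre $\BP^1$. Let $D$ be an effective anticanonical divisor and put $S=\oS\setminus D$. We fix a trivialisation of $\omega_S$ with polar divisor $D$. Let $\cL$ be a line bundle on $\oS$ of degree $n$ on the fibres, with class $\beta\in\NS(\oS)$, and let $B\subset|\cL|$ be the open set of curves contained in $S$. We assume that $\beta^2>0$ and that $B$ contains an integral curve.
\end{setting}

The curves in $B$ have arithmetic genus $g_\beta=\beta^2/2+1$. We denote by $m$ the divisibility of $\beta$ in $\NS(\oS)$. This lattice is unimodular, so the degrees on $\beta$ of the line bundles of $\oS$ form the group $m\BZ$. In particular $m$ divides $n$.

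\begin{example}\label{ex:higgs}
Let $\BP(\cO_X\oplus K_X)=T^*X\cup X_\infty$, with anticanonical divisor $D=2X_\infty$. Consider a meromorphic Higgs field of rank $n$ with irreducible characteristic polynomial, and let $\Sigma$ be the closure of its spectral curve. Suppose that $\Sigma$ meets $D$ at a point where $D$ has multiplicity $a$, and blow up this point. The strict transform of $D$ plus $a-1$ times the exceptional curve is again an effective anticanonical divisor, and its intersection number with the strict transform of $\Sigma$ is smaller than $\Sigma\cdot D$. After finitely many steps the two curves are disjoint. Taking $\cL=\cO(\Sigma)$ we are in Setting~\ref{setting} as soon as $g_\beta\ge2$, which is automatic for $g\geq 2$.

The curves in $B$ are the spectral curves with the singular behaviour prescribed by $\Sigma$, see \cite[\S8.3]{KS}. The translation between sheaves on $S$ and Higgs bundles with filtrations at the poles is worked out in \cite{Szabo,DDP,LL} for unramified polar parts and in \cite{CDDNP} for a family of ramified ones. Without poles, $S=T^*X$ and $m=n$.
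\end{example}

The next lemma replaces the Hitchin section.

\begin{lemma}\label{lem:D}
There is a line bundle $\cD$ on $\oS$ such that $\det R\pi_*(\cD|_C)\cong\cO_X$ for all $C\in B$.
\end{lemma}
\begin{proof}
For any $\cD$, the line bundle
\[
\det R\pi_*(\cD|_C)\cong\det R\pi_*\cD\otimes\bigl(\det R\pi_*(\cD\otimes\cL^{-1})\bigr)^{-1}
\]
is independent of $C$ and has degree $\cD\cdot\beta-\beta^2/2+n(g-1)$. Write $\beta=m\beta_0$. Since $\beta_0\cdot K_{\oS}=0$, the number $\beta_0^2$ is even, so $m$ divides $\beta^2/2$. As $m$ also divides $n$, we can choose $\cD$ so that the degree is zero. Tensoring $\cD$ with $\pi^*A$, for $A\in J$, multiplies the determinant by $A^n$. A suitable $A$ makes it trivial.
\end{proof}

\subsection{The moduli spaces}

\subsubsection*{Construction}
For a pure $1$-dimensional sheaf $\cF$ with Fitting support in $B$, put $\delta(\cF)=\det R\pi_*\cF$. We call $d=\deg\delta(\cF)=\chi(\cF)+n(g-1)$ the degree of $\cF$. An ample class $H$ on $\oS$ defines the slope $\chi(\cF)/(H\cdot c_1(\cF))$ and hence a notion of stability.

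\begin{definition}
The pair $(d,H)$ is \emph{generic} if $\gcd(d,m)=1$ and every $H$-semistable sheaf of degree $d$ with Fitting support in $B$ is stable. In that case $\M_d$ denotes the moduli space of these sheaves, and $h\colon\M_d\to B$ denotes the support map.
\end{definition}

The variety $\M_d$ is the preimage of $B$ in Simpson's projective moduli space \cite{Simpson}, so $h$ is projective. The moduli stack is a $\BG_m$-gerbe over $\M_d$. If $\gcd(d,m)=1$ and $\chi\ne0$, then $(d,H)$ is generic for all $H$ outside a locally finite set of hyperplanes.

\begin{rmk}
Parabolic weights are often encoded by a twisted slope $(\chi+W\cdot c_1)/(H\cdot c_1)$ with $W\in\NS(\oS)_\BQ$. This gives no new moduli spaces. If $\mu$ is the twisted slope of $\cF$ and $a\gg0$, then $\cF$ is twisted stable if and only if $\cF(anH)$ is stable for the ample class $(\mu+an)H-W$. This operation preserves the degree modulo $n$.
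\end{rmk}

\subsubsection*{Deformation theory}
The Jacobian acts on $\M_d$ by $\cF\mapsto\cF\otimes\pi^*A$. From now on we omit $\pi^*$ in such tensor products.

\begin{lemma}\label{lem:smooth}
The space $\M_d$ is smooth of dimension $2g_\beta$ and carries a $J$-invariant non-degenerate $2$-form.
\end{lemma}
\begin{proof}
Let $\M^+$ be the moduli scheme of all stable sheaves of class $\beta$ and degree $d$ with support in $S$, and let $\cF$ be an \'etale local universal family. The relative $\Ext^0(\cF,\cF)$ is generated by the identity, compatibly with base change. Since $\omega_S$ is trivial, the relative $\Ext^2$ is its dual. Hence the relative $\Ext^1$ is locally free of rank $\beta^2+2$ and commutes with base change. Thus $\Omega^1_{\M^+}$ is locally free, which in characteristic zero implies that $\M^+$ is smooth. The Yoneda product and the trace give the $2$-form, as in \cite{Mukai}.

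It remains to see that $\M_d$ is open and closed in $\M^+$. Some component $D_0$ of $D$ dominates $X$, so the restriction $\Pic^0(\oS)=J\to\Pic(D_0)$ has finite kernel. The determinant on $\oS$ of a sheaf in $\M^+$ is trivial on $D_0$, and so takes only finitely many values.
\end{proof}

Let $\omega_d$ be the Pfaffian of this $2$-form. It is a $J$-invariant volume form on $\M_d$.

\subsubsection*{The determinant}
The map $\delta\colon\M_d\to\Pic^d_X$ satisfies $\delta(\cF\otimes A)=\delta(\cF)\otimes A^n$. It is therefore smooth, and its fibres are isomorphic to each other. We set
\[
\cM_d=\delta^{-1}(\cO(dx_0)),\qquad \hM_d=[\cM_d/\Gamma],\qquad \nu=\dim\cM_d=2g_\beta-g .
\]
Dividing $\omega_d$ by a fixed invariant volume form of $J$ gives a $\Gamma$-invariant volume form on every fibre of $\delta$.

We use $\cO(dx_0)$ to identify $\Pic^d_X$ with $J$. Then $\M_d$ is the quotient of $\cM_d\times J$ by the antidiagonal action of $\Gamma$, and $\delta$ is induced by $[n]\colon J\to J$. Write $[n]_*\BC=\bigoplus_\kappa\BL_\kappa$, where a subscript $\kappa$ denotes the summand on which $\Gamma$ acts by pull-back through the character $\kappa$. The K\"unneth formula gives
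\begin{equation}\label{eq:kunneth}
R(h,\delta)_*\BC_{\M_d}\cong\bigoplus_\kappa\bigl(Rh_*\BC_{\cM_d}\bigr)_\kappa\boxtimes\BL_\kappa\qquad\text{on }B\times J .
\end{equation}

A line bundle with a trivialisation of its $n$-th power defines a $\mu_n$-torsor, and hence a rank one local system. For $\gamma\in\Gamma$, let $\kappa_\gamma$ be the unique character such that the pull-back of $\BL_{\kappa_\gamma}$ along $x\mapsto\cO(x-x_0)$ is the local system defined by $\gamma$. The bijection $\gamma\mapsto\kappa_\gamma$ is the Weil pairing, and this description fixes its sign.

\subsubsection*{Smooth spectral curves}
Let $B^{sm}\subset B$ be the locus of smooth connected curves.

\begin{lemma}\label{lem:curves}
The open set $B^{sm}$ is dense. For $C\in B^{sm}$ the map $\pi^*\colon J\to\Pic^0_C$ is injective.
\end{lemma}
\begin{proof}
The line bundles on integral curves form a non-empty open subset of $\M_d$, whose fibres over $B$ have dimension $g_\beta$. Hence $\dim B=g_\beta$ by Lemma~\ref{lem:smooth}. For an integral $C\in B$ it follows that $H^0(\cL)$ maps onto $H^0(\cL|_C)=H^0(\omega_C)$. The dualising sheaf of an integral Gorenstein curve of positive genus is globally generated. So $|\cL|$ has no base points, and Bertini's theorem applies.

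If $\pi^*$ is not injective for some $C\in B^{sm}$, then $C\to X$ factors through a non-trivial connected \'etale cover $X'\to X$ that is Galois. The preimage of $C$ in $\oS\times_XX'$ then consists of several disjoint curves of self-intersection $\beta^2>0$. This contradicts the Hodge index theorem.
\end{proof}

For $C\in B^{sm}$, the kernel $P_C$ of $\Nm\colon\Pic^0_C\to J$ is therefore an abelian variety, with dual $P_C^\vee=\Pic^0_C/\pi^*J$. The natural map $\lambda\colon P_C\to P_C^\vee$ is the restriction of the principal polarisation of $\Pic^0_C$, and its kernel is $\Gamma$. We identify $\Pic^d_C$ with $h^{-1}(C)\subset \M_d$ by $\cN\mapsto\cN\otimes\cD$. By Lemma~\ref{lem:D} this turns $\delta$ into $\Nm$.

Over $B^{sm}$, the space $\M_d$ is a torsor under the relative Jacobian. A volume form on it is thus the same as a trivialisation of the line bundle on $B^{sm}$ with fibres $\det(T_CB)^\vee\otimes\det H^1(\cO_C)^\vee$.

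\begin{lemma}\label{lem:forms}
Up to sign, the trivialisation defined by $\omega_d$ does not depend on $(d,H)$.
\end{lemma}
\begin{proof}
Let $\cF$ be a line bundle on $C$, and let $N_C\cong\omega_C$ be the normal bundle. The local-to-global spectral sequence gives $\Ext^2(\cF,\cF)=H^1(N_C)$ and an exact sequence
\[
0\to H^1(\cO_C)\to\Ext^1(\cF,\cF)\to H^0(N_C)\to0,
\]
which is the tangent sequence of $h$. The subspace $H^1(\cO_C)$ is isotropic because $H^2(\cO_C)=0$. The Pfaffian is therefore determined by the induced pairing of $H^1(\cO_C)$ with $H^0(N_C)$. This pairing is the cup product followed by the trace $H^1(\omega_C)\to\BC$, that is, Serre duality on $C$ (compare \cite[\S8]{DM}). It does not involve $\cF$.
\end{proof}

\subsection{Fixed loci and twisted sectors}\label{ssec:sectors}
Let $(e,H')$ be a second generic pair and let $\gamma\in\Gamma$. The fixed locus $\cM_e^\gamma$ is smooth. Its normal spaces in $\cM_e$ are those of $\M_e^\gamma$ in $\M_e$, so they are symplectic representations of $\gamma$. In particular its components have even codimension. We put $Z_\gamma=[\cM^\gamma_e/\Gamma]$ and write $Z_\gamma=\bigsqcup_c Z^c_\gamma$ according to codimension.

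Let $\cF$ be an \'etale local universal family on $\cM_e^\gamma$. Since stable sheaves are simple, $\mathcal H=\Hom(\cF,\cF\otimes\gamma)$ is a line bundle on the base. Put $\cT_\gamma=\mathcal H^{-1}\boxtimes\gamma$. Evaluation gives a canonical isomorphism $\cF\to\cF\otimes\cT_\gamma$, whose $n$-th iterate trivialises $\cT_\gamma^{n}$. The construction does not change when $\cF$ is tensored with a line bundle from the base or from $X$. It therefore defines a $\mu_n$-torsor, and a local system, on $Z_\gamma\times X$. We denote both by $\cT_\gamma$. On each slice $\{z\}\times X$ it is the local system defined by $\gamma$, and $\cT_{\gamma^{-1}}\cong\cT_\gamma^{-1}$.

\begin{definition}
Let $T_\gamma$ be the restriction of $\cT_\gamma$ to $Z_\gamma\times\{x_0\}$. For $B'\subset B$ the \emph{twisted stringy cohomology} is
\[
H^i_{c,\mathrm{st}}(\hM_e|_{B'},\alpha^d)=\bigoplus_{\gamma\in\Gamma}\bigoplus_cH_c^{i-c}\bigl(Z^c_\gamma|_{B'},T^d_\gamma\bigr)(-c/2).
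\]
\end{definition}

Here is the meaning of $\alpha$. If the elements of $\Gamma$ are rigidified at $x_0$, then $\Gamma$ acts on the moduli stack, and the quotient is a $\BG_m$-gerbe $\alpha$ on $\hM_e$. The local systems $T_\gamma$ are its transgressions and $c/2$ is the fermionic shift, so this is the definition of \cite[\S4]{HT03}. Each summand is an isotypic component for $\Gamma\times\mu_n$ in the cohomology of a variety, and so it has mixed Hodge numbers.

\section{$p$-adic integration}\label{sec:padic}

\subsection{The measure on the moduli spaces}\label{ssec:measure}
Choose a finitely generated subring $R\subset\BC$, smooth over $\BZ$ and containing $1/n$ and $\zeta=\exp(2\pi i/n)$, over which everything in Section~\ref{sec:moduli} is defined (see \cite{Langer} for the relative moduli spaces). This includes $x_0$, $\cD$, the elements of $\Gamma$, and a line bundle on $\oS$ of degree $m$ on $\beta$. After enlarging $R$ we may assume the following.
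\begin{itemize}
\item The spaces $\M_d$ and $\M_e$ are projective over $B$ and smooth over $\Pic_X$, and the moduli stacks are $\BG_m$-gerbes over them.
\item The forms $\omega_d$ and $\omega_e$ vanish nowhere.
\item The set $B^{sm}$ is dense in every fibre of $B$, and the isomorphisms and identities of Section~\ref{sec:moduli} hold over $R$.
\end{itemize}
We also fix a prime $\ell$ invertible in $R$ and an isomorphism $\overline\BQ_\ell\cong\BC$.

Let $R\to k$ be a homomorphism to a finite field with $q$ elements and characteristic $p$. Lift it to the ring of Witt vectors $\cO=W(k)$, and let $F$ be the fraction field of $\cO$. Until \S\ref{ssec:conclusion} we work over $\cO$.

A volume form on a smooth $F$-variety defines a measure on its $F$-points, for which subvarieties of smaller dimension are negligible. Suppose that the form extends to a volume form on a smooth $\cO$-model of relative dimension $\nu$. Then the $\cO$-points with a given reduction have volume $q^{-\nu}$ \cite[\S2.2]{Weil}.

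For $b\in B(k)$, let $U_b$ be the set of points of $B(\cO)\cap B^{sm}(F)$ reducing to $b$, with the measure $\mu_B$ given by a local volume form of $B$. By Lemma~\ref{lem:forms}, each $C\in U_b$ comes with one invariant volume form on $P_C$ that serves as the relative volume form for all fibres of $\delta$, in both degrees $d$ and $e$. We denote by $\mu_C$ the resulting measure on the $F$-points of any $P_C$-torsor.

Let $\Lambda$ be a line bundle of degree $d$ on $X_\cO$, and let $\M_d(b,\Lambda)$ be the fibre of $(h,\delta)$ over $(b,\Lambda_k)$. Since $h$ is proper, every $F$-point of $\M_d$ lying over $U_b$ is integral. Fubini's theorem gives
\begin{equation}\label{eq:sl}
q^{-\nu}\,\#\M_d(b,\Lambda)(k)=\int_{C\in U_b}\mu_C\bigl(\Nm^{-1}(\Lambda)(F)\bigr)\,d\mu_B .
\end{equation}

\subsection{The measure on twisted points}
Let $E=F^{nr}(p^{1/n})$. Its Galois group is topologically generated by two commuting elements: the inertia element $\tau$ with $\tau(p^{1/n})=\zeta p^{1/n}$, and the Frobenius $\varphi$ that fixes $p^{1/n}$. Every continuous homomorphism $\Gal(\bar F/F)\to\Gamma$ factors through this group. Hence $H^1(F,\Gamma)=\Gamma\times\Gamma$. For $\gamma,\eta\in\Gamma$ put
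\[
Y^{\gamma,\eta}=\{y\in\cM_e(\cO_E)\;:\;\tau y=\gamma y,\ \varphi y=\eta y\}.
\]
This is an open subset of the $F$-points of the twist of $\cM_e$ by $(\gamma,\eta)$. The volume form descends to the twist, so $Y^{\gamma,\eta}$ carries a measure. The reduction $\bar y$ of a point $y\in Y^{\gamma,\eta}$ lies in $\cM_e^\gamma(\bar k)$ and satisfies $\varphi\bar y=\eta\bar y$. It thus defines a point $z(y)\in Z_\gamma(k)$.

The next lemma is the orbifold formula of \cite{DL} and \cite[\S4]{GWZ} in our situation.

\begin{lemma}\label{lem:orbifold}
Let $\bar y\in\cM^\gamma_e(\bar k)$ satisfy $\varphi\bar y=\eta\bar y$, and let $c$ be the codimension of $\cM_e^\gamma$ at $\bar y$. The points of $Y^{\gamma,\eta}$ reducing to $\bar y$ have volume $q^{-\nu+c/2}$.
\end{lemma}
\begin{proof}
Replacing $\cM_e$ by its unramified twist by $\eta$, we may assume that $\eta$ is trivial and $\bar y$ is rational. Choose \'etale coordinates $t_1,\dots,t_\nu$ centred at $\bar y$ with $\gamma^*t_j=\zeta^{a_j}t_j$ and $1\le a_j\le n$. They identify our set with $\prod_jp^{a_j/n}\cO$, whose volume is $q^{-\sum_j a_j/n}$. Exactly $\nu-c$ of the $a_j$ equal $n$. The normal space is symplectic, so the others can be grouped in pairs with sum $n$. Hence $\sum_j a_j/n=\nu-c/2$.
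\end{proof}

\section{Brauer classes and Lichtenbaum duality}\label{sec:duality}

\subsection{Duality for curves}
Let $C$ be a smooth projective geometrically connected curve over $F$. We distinguish the group $\Pic(C)$ of line bundles from the group $\Pic_C(F)$ of rational points of the Picard scheme. They are related by the exact sequence
\[
0\to\Pic(C)\to\Pic_C(F)\xrightarrow{\ \ob\ }\Br(F)\to\Br(C).
\]
For $\xi\in\Br(C)$ and a divisor $\sum_x a_xx$, put
\[
\Bigl\langle\xi,\sum_x a_xx\Bigr\rangle_C=\sum_x a_x\inv_{F(x)}(\xi|_x)\in\BQ/\BZ .
\]

\begin{theorem}[Lichtenbaum \cite{Li}]\label{thm:li}\leavevmode
\begin{enumerate}
\item This pairing factors through $\Pic(C)$, and it identifies $\Br(C)$ with the group of continuous homomorphisms $\Pic(C)\to\BQ/\BZ$.
\item If $\ob$ vanishes on $\Pic^0_C(F)$, then $\Pic^1_C(F)\neq\emptyset$.
\end{enumerate}
\end{theorem}

A proof of (2) through duality for Picard stacks is given in \cite[\S4.3]{COW}. For a finite map $\pi\colon C\to X$ one has $\langle\pi^*\xi,\cN\rangle_C=\langle\xi,\Nm\cN\rangle_X$.

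\subsection{Brauer classes split by a spectral curve}
Fix $C\in U_b$, regarded as a curve over $F$. In this subsection $X$ stands for $X_F$. Put
\[
G=\bigl(\Pic(C_{\bar F})/\pi^*\Pic(X_{\bar F})\bigr)^{\Gal(\bar F/F)}.
\]
The degree defines a homomorphism $G\to\BZ/n\BZ$, with fibres $G^j$. We have $G^0=P_C^\vee(F)$, and $G^e$ is the set of $F$-points of $\Nm^{-1}(\cO(ex_0))/\Gamma$. In other words, $G^e$ is the fibre of $\hM_e(F)$ over $C$.

Let $y\in G$ be represented by a line bundle $\cN$ on $C_{\bar F}$. The Galois conjugates of $\cN$ differ from it by line bundles from $X_{\bar F}$, through isomorphisms that are unique up to scalars. Hence $\mathcal End(\pi_*\cN)$ descends to an Azumaya algebra $\cA_y$ on $X$. We write $\partial y\in\Br(X)$ for its class.

\begin{lemma}\label{lem:exact}
The map $\partial$ is a homomorphism, and the sequence
\[
\Pic(C)\to G\xrightarrow{\ \partial\ }\Br(X)\xrightarrow{\ \pi^*\ }\Br(C)
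\]
is exact. On $\Pic_C(F)$ the map $\partial$ agrees, up to sign, with $\ob$ followed by $\Br(F)\to\Br(X)$.
\end{lemma}
\begin{proof}
Consider the \'etale sheaf $Q=\pi_*\BG_m/\BG_m$ on $X$. By Lemma~\ref{lem:curves} we have $H^0(X_{\bar F},Q)=0$. By Tsen's theorem $H^1(X_{\bar F},Q)=\Pic(C_{\bar F})/\pi^*\Pic(X_{\bar F})$. The Hochschild--Serre spectral sequence now gives $H^1(X,Q)=G$, and our sequence is part of the long exact sequence of $\BG_m\to\pi_*\BG_m\to Q$. The inclusion $\pi_*\BG_m\subset\GL(\pi_*\cO_C)$ induces $Q\subset\PGL(\pi_*\cO_C)$, and this identifies the boundary map with $\partial$ up to sign. If $y$ comes from $\Pic_C(F)$, then $\partial y$ and $\ob(y)$ are given by the same scalar $2$-cocycle.
\end{proof}

A line bundle $\Lambda$ of degree $d$ on $X_\cO$ therefore defines a character
\[
\psi_\Lambda\colon G\to\BC^\times,\qquad \psi_\Lambda(y)=\exp\bigl(2\pi i\langle\partial y,\Lambda\rangle_X\bigr).
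\]
Its order divides $n$, so it is locally constant. This character detects the rational points of the $\SL_n$-fibre.

\begin{proposition}\label{prop:dichotomy}
One of the following holds.
\begin{enumerate}
\item The torsor $\Nm^{-1}(\Lambda)$ has an $F$-point, every $G^j$ is non-empty, and $\psi_\Lambda=1$.
\item The torsor $\Nm^{-1}(\Lambda)$ has no $F$-point, and $\psi_\Lambda$ is non-trivial on $G^0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with an observation that is also used in \cite[\S5]{COW}. A point of $\Pic^d_C(F)$ extends to an $\cO$-point of $\M_d$. Since $\Br(\cO)=0$, it lifts to the moduli stack, and so it comes from a line bundle on $C$. The curve $C$ also has a line bundle of degree $m$, and $\gcd(d,m)=1$. Hence:
\begin{equation}\label{eq:index}
\text{if }\Pic^d_C(F)\ne\emptyset\text{, then $C$ has a line bundle of degree $1$.}
\end{equation}

Suppose that $\Nm^{-1}(\Lambda)$ has an $F$-point. By the observation, $\Lambda=\Nm\cN$ for some $\cN\in\Pic(C)$. Then $\langle\partial y,\Lambda\rangle_X=\langle\pi^*\partial y,\cN\rangle_C=0$ for all $y\in G$. Every $G^j$ is non-empty by \eqref{eq:index}, so (1) holds.

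It remains to show that $\Nm^{-1}(\Lambda)$ has an $F$-point whenever $\psi_\Lambda$ is trivial on $G^0$. Let $y\in\Pic^0_C(F)$. By Lemma~\ref{lem:exact}, the equality $\psi_\Lambda(y)=1$ says that $d\cdot\ob(y)=0$. The class $\ob(y)$ dies on $C$, and pairing it with a line bundle of degree $m$ gives $m\cdot\ob(y)=0$. Thus $\ob$ vanishes on $\Pic^0_C(F)$. By Theorem~\ref{thm:li}(2) and \eqref{eq:index}, the curve $C$ has a line bundle of degree $1$. Its class lies in the kernel of $\partial$ and generates $G/G^0$. So $\psi_\Lambda$ is trivial on all of $G$. By Lemma~\ref{lem:exact} this means that $\Lambda$ is orthogonal to the kernel of $\Br(X)\to\Br(C)$.

The subgroup $\Nm\Pic(C)$ of $\Pic(X)$ contains $n\Pic(X)$, so it is open and of finite index. By Theorem~\ref{thm:li}(1) for $X$, any character of the quotient is given by a class $\xi\in\Br(X)$. The class $\pi^*\xi$ is orthogonal to $\Pic(C)$, and so it vanishes by the same theorem for $C$. All characters of the quotient are therefore trivial on $\Lambda$, and $\Lambda$ is a norm.
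\end{proof}

We also need the following count, which is taken from \cite[\S3]{GWZ}.

\begin{lemma}\label{lem:coker}
The group $P_C^\vee(F)/\lambda P_C(F)$ has order $|\Gamma|$.
\end{lemma}
\begin{proof}
There is an exact sequence
\[
0\to P_C^\vee(F)/\lambda P_C(F)\to H^1(F,\Gamma)\to H^1(F,P_C)[\lambda]\to0.
\]
Tate duality \cite[Corollary I.3.4]{Milne} identifies $H^1(F,P_C)$ with the dual of $P_C^\vee(F)$, functorially. Since $\lambda$ is self-dual, the two outer terms are dual to each other. The middle term has order $|\Gamma|^2$.
\end{proof}

Let $Y^{\gamma,\eta}_C$ be the fibre of $Y^{\gamma,\eta}$ over $C$. It maps to $G^e$, so we may view $\psi_\Lambda$ as a function on it.

\begin{corollary}\label{cor:fibre}
We have
\[
\mu_C\bigl(\Nm^{-1}(\Lambda)(F)\bigr)=\frac1{|\Gamma|}\sum_{\gamma,\eta\in\Gamma}\int_{Y^{\gamma,\eta}_C}\psi_\Lambda\,d\mu_C .
\]
\end{corollary}
\begin{proof}
The disjoint union of the sets $Y_C^{\gamma,\eta}$ is the preimage of $G^e$ in $\Nm^{-1}(\cO(ex_0))(\bar F)$. The push-forward of $\mu_C$ to $G^e$ is $G^0$-invariant, because the volume form descends to an invariant form on the quotient by $\Gamma$.

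In case (2) of Proposition~\ref{prop:dichotomy}, the set $G^e$ is empty or is a coset of a group on which $\psi_\Lambda$ is non-trivial. Both sides then vanish. In case (1), the non-empty sets $Y^{\gamma,\eta}_C$ are $P_C(F)$-torsors, and they correspond to the orbits of $\lambda P_C(F)$ on $G^e$. There are $|\Gamma|$ of them by Lemma~\ref{lem:coker}. Both sides then equal $\mu_C(P_C(F))$.
\end{proof}

\subsection{Hasse invariants of twisted points}
We now show that $\psi_\Lambda(y)$ depends only on the reduction of $y$. A general result of this kind for gerbes on orbifolds is proved in \cite[\S5]{GWZ}. Here a direct computation is possible.

For $z\in Z_\gamma(k)$, let $\cT_{\gamma,z}$ be the restriction of $\cT_\gamma$ to $\{z\}\times X_k$. For a divisor $\Delta=\sum_x a_xx$ on $X_k$ put
\[
t_{\gamma,z}(\Delta)=\prod_x\Tr(\Fr_x,\cT_{\gamma,z})^{a_x},
\]
where $\Fr$ denotes the geometric Frobenius. Suppose that $\Delta$ has degree $d$. Lift each point $x$ to a closed subscheme of $X_\cO$ that is \'etale over $\cO$, and let $\Lambda$ be the line bundle of the lifted divisor.

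\begin{lemma}\label{lem:hasse}
There is a universal sign $\epsilon$ such that $\psi_\Lambda(y)=t_{\gamma,z(y)}(\Delta)^\epsilon$ for all $y\in Y^{\gamma,\eta}$ lying over $B^{sm}(F)$.
\end{lemma}
\begin{proof}
We compare the two sides at each point $x$ separately. After an unramified extension of $F$, which changes neither $E$ nor $\tau$, we may assume that $x\in X(\cO)$. Rigidify the elements of $\Gamma$ at $x$.

The point $y$ is fixed by $\varphi^n$. It is therefore represented by a family $\cF$ of stable sheaves over the ring of integers of $E^{\varphi^n}$, whose Brauer group is trivial. Over this ring there are isomorphisms
\[
\tilde\tau\colon{}^\tau\cF\to\cF\otimes\gamma,\qquad\tilde\varphi\colon{}^\varphi\cF\to\cF\otimes\eta,
\]
which we regard as semilinear operators. As $\cF$ is simple, $\tilde\tau^n$ and $\tilde\varphi^n$ are units, and $\tilde\varphi\tilde\tau=u\,\tilde\tau\tilde\varphi$ for a unit $u$. The unit $\tilde\tau^n$ is $\tau$-invariant, so it is an $n$-th power in $F^{nr}$. After extending scalars to $\cO_E$ we may thus rescale $\tilde\tau$, changing $u$ accordingly, so that $\tilde\tau^n=1$.

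The reduction of $\tilde\tau$ is an isomorphism $\cF_{\bar k}\to\cF_{\bar k}\otimes\gamma$ whose $n$-th iterate is the identity. By \S\ref{ssec:sectors}, such isomorphisms form the $\mu_n$-torsor inverse to $\cT_{\gamma,z(y)}|_x$. Frobenius acts on them by conjugation with $\tilde\varphi$, that is, by the residue $\bar u$ of $u$.

From $(u\tilde\tau)^n=1$ we see that $u$ has norm $1$ in $E/F^{nr}$. By Hilbert's Theorem 90 we can write $u=\tau(a)/a$, where $a$ is $p^{j/n}$ times a unit for some $j\in\BZ$. Then $\bar u=\zeta^j$.

The operators $\tilde\tau$ and $\tilde\varphi$ act on the $E$-vector space $V=(\pi_*\cF_E)|_x$, and $a\tilde\varphi$ commutes with $\tilde\tau$. Since $\cD$ is defined over $F$, the class $\partial y|_x$ is that of the algebra of endomorphisms of $V$ commuting with $\tilde\tau$ and $\tilde\varphi$. This is the endomorphism algebra of the isocrystal $(V^{\tilde\tau},a\tilde\varphi)$. The isocrystal is isoclinic of slope $j/n$, because $\tilde\varphi^n$ acts by a unit on the $E^{\varphi^n}$-form of $V$. Its endomorphism algebra has Hasse invariant $\pm j/n$, with a sign that depends only on conventions. Hence $\exp(2\pi i\inv(\partial y|_x))=\bar u^{\pm1}$, as required.
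\end{proof}

\section{Main theorem}

\subsection{Statement and comparison of traces}
For $\gamma\in\Gamma$ consider the following complexes on $B$:
\[
K_\gamma=\bigl(Rh_*\BC_{\cM_d}\bigr)_{\kappa_\gamma},\qquad K'_\gamma=\bigoplus_cRh_*\bigl(T^d_\gamma|_{Z^c_\gamma}\bigr)[-c](-c/2).
\]
We use the same letters for their $\ell$-adic versions over $R$.

\begin{theorem}\label{thm:main}
In Setting~\ref{setting}, let $(d,H)$ and $(e,H')$ be generic, and let $\gamma\in\Gamma$.
\begin{enumerate}
\item The complexes $K_\gamma$ and $K'_\gamma$ on the complex variety $B$ are isomorphic.
\item For every locally closed $B'\subset B$ and every $i$, the groups $H^i_c(B',K_\gamma)$ and $H^i_c(B',K'_\gamma)$ have the same mixed Hodge numbers.
\end{enumerate}
\end{theorem}

By proper base change, the groups in (2) are those of Theorem~\ref{thm:intro}. The main step of the proof is the following identity.

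\begin{proposition}\label{prop:traces}
For every homomorphism from $R$ to a finite field $k$ and every $b\in B(k)$,
\[
\Tr(\Fr_b,K_\gamma)=\Tr(\Fr_b,K'_\gamma).
\]
\end{proposition}
\begin{proof}
Let $A\in J(k)$ be represented by a divisor $\Delta_0$ of degree zero on $X_k$. Put $\Delta=dx_0+\Delta_0$, and choose $\Lambda$ as in Lemma~\ref{lem:hasse}. Insert Corollary~\ref{cor:fibre} into \eqref{eq:sl} and apply Fubini's theorem to each $Y^{\gamma,\eta}$. We get
\[
q^{-\nu}\,\#\M_d(b,\Lambda)(k)=\frac1{|\Gamma|}\sum_{\gamma,\eta}\int_{Y^{\gamma,\eta}\cap h^{-1}(U_b)}\psi_\Lambda .
\]
The points over singular curves are negligible, so Lemmas~\ref{lem:orbifold} and~\ref{lem:hasse} compute the integrals. The groupoid $Z_\gamma(k)$ is the quotient by $\Gamma$ of the set of pairs $(\bar y,\eta)$ with $\varphi\bar y=\eta\bar y$. Writing $c(z)$ for the codimension at $z$, we obtain
\begin{equation}\label{eq:count}
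\#\M_d(b,\Lambda)(k)=\sum_{\gamma\in\Gamma}\ \sum_{z\in Z_\gamma(k),\ h(z)=b}\frac{q^{c(z)/2}}{|\Aut(z)|}\,t_{\gamma,z}(\Delta)^\epsilon .
\end{equation}
We may drop $\epsilon$, because $Z_{\gamma^{-1}}=Z_\gamma$ and $\cT_{\gamma^{-1}}\cong\cT_\gamma^{-1}$.

The local system $\cT_{\gamma,z}$ differs from the pull-back of $\BL_{\kappa_\gamma}$ to $X_k$ by a geometrically constant twist. Such a twist does not affect divisors of degree zero, and $\BL_{\kappa_\gamma}$ is multiplicative on $J$. Hence
\[
t_{\gamma,z}(\Delta)=\Tr(\Fr_z,T_\gamma^d)\,\Tr(\Fr_A,\BL_{\kappa_\gamma}).
\]
Now apply the Grothendieck--Lefschetz formula to both sides of \eqref{eq:count}, using \eqref{eq:kunneth} on the left. This gives
\[
\sum_\gamma\Tr(\Fr_b,K_\gamma)\Tr(\Fr_A,\BL_{\kappa_\gamma})=\sum_\gamma\Tr(\Fr_b,K'_\gamma)\Tr(\Fr_A,\BL_{\kappa_\gamma})
\]
for every $A\in J(k)$. Since $\Gamma\subset J(k)$, Lang's theorem gives $J(k)/nJ(k)\cong H^1(k,\Gamma)=\Gamma$. The functions $A\mapsto\Tr(\Fr_A,\BL_\kappa)$ are therefore distinct characters of $J(k)$. They are linearly independent, and the proposition follows.
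\end{proof}

\subsection{Proof of the theorem and consequences}\label{ssec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R\to k$ be as above. The varieties $\cM_d$ and $\cM_e^\gamma$ are smooth over $k$ and proper over $B_k$, and $T_\gamma$ has finite order. So $K_\gamma$ and $K'_\gamma$ are pure of weight $0$ on $B_k$. By Proposition~\ref{prop:traces}, applied to all finite extensions of $k$, they have the same class in the Grothendieck group \cite[Th\'eor\`eme 1.1.2]{Laumon}. The $j$-th perverse cohomology sheaf of either complex is pure of weight $j$, so there is no cancellation between different degrees. Hence:
\begin{equation}\label{eq:ss}
{}^p\mathcal H^j(K_\gamma)\text{ and }{}^p\mathcal H^j(K'_\gamma)\text{ have the same simple constituents on $B_k$,}
\end{equation}
counted with multiplicity. Over $\bar k$, a pure complex is the direct sum of its shifted perverse cohomology sheaves, and these are semisimple \cite[5.4.5, 5.3.8]{BBD}. Thus $K_\gamma\cong K'_\gamma$ on $B_{\bar k}$.

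Over $\BC$, both complexes are sums of shifted simple perverse sheaves of geometric origin. By \cite[\S\S6.1--6.2]{BBD} we can choose $R$ and $k$ so that these finitely many sheaves specialise to pairwise non-isomorphic simple perverse sheaves on $B_{\bar k}$. Their multiplicities in each degree therefore agree. This proves (1).

For (2), enlarge $R$ so that $B'$ is defined over it. Filter each complex on $B_k$ by its perverse truncations, and refine this by composition series of the perverse cohomology sheaves. These filtrations split over $\bar k$. So the induced spectral sequences for $H^*_c(B'_{\bar k},-)$ degenerate, and they are Frobenius-equivariant. By \eqref{eq:ss}, Frobenius has the same characteristic polynomial on $H^i_c(B'_{\bar k},K_\gamma)$ and on $H^i_c(B'_{\bar k},K'_\gamma)$, for every $i$ and every $R\to k$.

We finish with the argument of \cite{Ito} and \cite[\S2]{GWZ}. After localising $R$, we may assume that both cohomology groups form local systems compatible with base change, and that their mixed Hodge numbers are locally constant on the complex points of $\operatorname{Spec}R$. Choose a $\overline\BQ$-point in the component of our given complex point. It yields two Galois representations of a number field. By Chebotarev's theorem they have the same semisimplification. The same then holds for their weight graded pieces, since these are distinguished by the absolute values of Frobenius eigenvalues. Up to Tate twists, each graded piece is a sum of isotypic components, for finite groups, of graded pieces of the cohomology of varieties. By the Hodge--Tate comparison theorem \cite{Faltings}, its Hodge--Tate weights at the embedding given by $\overline\BQ_\ell\cong\BC$ determine its Hodge numbers. Hodge--Tate weights depend only on the semisimplification, and (2) follows.
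\end{proof}

Summing (2) over $\gamma$ gives \eqref{eq:tms}. Part (1) shows in addition that the perverse filtrations on the two sides have graded pieces of the same dimensions.

\begin{corollary}\label{cor:indep}
For generic $(d,H)$, the complex $Rh_*\BC_{\cM_d}$ with its $\Gamma$-action does not depend on $H$. Its $\Gamma$-invariant part depends on neither $d$ nor $H$. The same holds for the corresponding mixed Hodge numbers.
\end{corollary}
\begin{proof}
The complex $K'_\gamma$ does not involve $H$. For trivial $\gamma$ it does not involve $d$ either.
\end{proof}

\begin{corollary}\label{cor:ram}
Suppose that for some $x\in X$ every component of $\pi^{-1}(x)\cap S$ has multiplicity divisible by $s$. Then $H^*(\cM_d,\BC)_\kappa=0$ unless the order of $\kappa$ divides $n/s$. In particular $\Gamma$ acts trivially on the cohomology if $s=n$.
\end{corollary}
\begin{proof}
Let $\kappa=\kappa_\gamma$ have order $r$, and suppose that its isotypic component is non-zero. By Theorem~\ref{thm:main}, some stable sheaf $\cF$ satisfies $\cF\cong\cF\otimes\gamma$. Normalise this isomorphism so that its $r$-th iterate is the identity. Then $\cF$ is the direct image of a sheaf on $S\times_XX_\gamma$, where $X_\gamma\to X$ is the \'etale cover of degree $r$ defined by $\gamma$. The support of that sheaf is a proper curve of degree $n/r$ over $X_\gamma$. Computing this degree on a fibre above $x$ shows that $s$ divides $n/r$.
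\end{proof}

In Example~\ref{ex:higgs}, the multiplicities in Corollary~\ref{cor:ram} record the ramification of the polar parts at $x$.

\end{document}
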